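\documentclass[12pt,centertags,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Ac}{\mathscr{A}}
\newcommand{\ddc}{dd^c}
\newcommand{\ep}{\epsilon}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}

\title{Exponential mixing for all polynomial-like maps of $\C^k$}
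\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the equilibrium measure of every polynomial-like map of topological degree at least two is exponentially mixing for plurisubharmonic observables, is Bernoulli, and has positive Lyapunov exponents. No condition on the dynamical degrees is needed. We also show that the usual condition, large topological degree, fails exactly when the filled Julia set lies in a proper analytic subset.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $V$ be a bounded convex open subset of $\C^k$ and let $U\Subset V$ be open. A proper holomorphic map $f:U\to V$ is called \textit{polynomial-like}. It is a ramified covering, and we always assume that its \textit{topological degree} $d$ is at least $2$. These maps were introduced by Douady and Hubbard \cite{DH} for $k=1$ and by Dinh and Sibony \cite{DS03} in general. Examples are given by polynomial maps with $\|f(z)\|\geq 2\|z\|$ near infinity, and by their small holomorphic perturbations over a large ball. In general one has neither a Green function nor an action on cohomology to work with.
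\medskip

Put $U_n:=f^{-n}(V)$, so that $U_{n+1}\Subset U_n$. The compact set $K:=\bigcap U_n$ is the \textit{filled Julia set}. The \textit{transfer operator} is
$$\Lambda\varphi(x):=\frac1d\sum_{f(y)=x}\varphi(y),$$
where preimages are counted with multiplicity. If $\varphi$ is plurisubharmonic (p.s.h.) or continuous on $U_n$, then so is $\Lambda^n\varphi$ on $V$. Dinh and Sibony constructed a probability measure $\mu$ on $K$, the \textit{equilibrium measure}, with the following properties (see \cite{DS03} and \cite[Section 2.2]{DS10}).
\begin{enumerate}
\item[(A)] It is invariant, mixing, of entropy $\log d$, and $\lp\mu,\Lambda\varphi\rp=\lp\mu,\varphi\rp$. Hence $\Lambda$ is the adjoint of the composition with $f$.
\item[(B)] If $\varphi$ is p.s.h.\ near $K$ and $\mu$-integrable, then $\Lambda^n\varphi\to\lp\mu,\varphi\rp$ in $L^1_{\rm loc}(V)$. By Hartogs' lemma, $\sup_V\Lambda^n\varphi\to\lp\mu,\varphi\rp$ as well.
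\item[(C)] The function $\log|\Jac f|$ is $\mu$-integrable.
\end{enumerate}

The finer part of their theory rests on an extra hypothesis. The map $f$ has \textit{large topological degree} if the masses of the direct images of positive closed $(1,1)$-currents under $f^n$ grow uniformly at a rate $d^*_{k-1}<d$. This holds if and only if all p.s.h.\ functions on $V$ are $\mu$-integrable \cite[Section 2.3]{DS10}. Under this hypothesis, it is shown in \cite{DS03} that $\mu$ is exponentially mixing, has positive Lyapunov exponents, and describes the distribution of the repelling periodic points. Later work on bifurcations and on measures of large entropy keeps the same hypothesis, see e.g.\ \cite{BBR,Bia,BR}. We refer to \cite{BDR} for the dynamical degrees.

The hypothesis can fail, as the map $(z,w)\mapsto(z^2,2w)$ shows. To our knowledge, it has remained open since \cite{DS03} whether these three conclusions hold without it, and no rate of mixing was known in general, even for smooth observables. We prove all three for every polynomial-like map. We begin with mixing.

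\begin{theorem}\label{mixing}
Let $f$ be any polynomial-like map of topological degree $d\geq2$. There is $0<\theta<1$ with the following property. For every open neighborhood $D$ of $K$ there is $c>0$ such that
$$\Big|\int\Phi\,(\psi\circ f^{m+n})\,d\mu-\Big(\int\Phi\,d\mu\Big)\Big(\int\psi\,d\mu\Big)\Big|\leq c\,\theta^n\|\psi\|_{L^\infty(\mu)}\prod_{j=0}^m\|\varphi_j\|_{L^\infty(D)}$$
for all $m,n\geq0$, all $\psi\in L^\infty(\mu)$ and all bounded p.s.h.\ functions $\varphi_0,\dots,\varphi_m$ on $D$, where $\Phi:=\varphi_0(\varphi_1\circ f)\cdots(\varphi_m\circ f^m)$.
\end{theorem}

\begin{remark}\rm
The constants do not depend on the number of observables. Mixing of all orders at the rate $\theta$ follows by induction. By duality, the case $m=0$ says that $\Lambda^n\varphi\to\lp\mu,\varphi\rp$ exponentially fast in $L^1(\mu)$ for bounded p.s.h.\ $\varphi$. This extends to $\Cc^2$ functions by linearity and to H\"older functions by convolution. As these functions are bounded, the convergence is also exponential in $L^2(\mu)$. Gordin's theorem \cite{Gor} then gives the central limit theorem for all of them, with a variance that may vanish.
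\end{remark}

The same argument applies to arbitrary functions of an itinerary and determines the measurable dynamics.

\begin{theorem}\label{bernoulli}
For every polynomial-like map $f$ of topological degree $d\geq2$, the natural extension of $(f,\mu)$ is isomorphic to the Bernoulli shift on $d$ symbols with equal weights.
\end{theorem}

Along the way we find exactly when the hypothesis of Dinh and Sibony holds.

\begin{theorem}\label{dichotomy}
For a polynomial-like map $f:U\to V$ with $d\geq 2$, the following are equivalent:
\begin{enumerate}
\item $f$ has large topological degree;
\item $K$ is not pluripolar;
\item $K$ is not contained in a proper analytic subset of $V$.
\end{enumerate}
\end{theorem}

For instance, a single attracting cycle forces $f$ to have large topological degree.

Now fix a convex open set $W$ with $U\Subset W\Subset V$ and put $\omega:=\ddc\|z\|^2$. The \textit{dynamical degree} of order $k-1$ is
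$$d_{k-1}:=\limsup_{n\to\infty}\Big(\int_W(f^n)_*\omega\wedge\omega^{k-1}\Big)^{1/n}.$$
It is at most $d^*_{k-1}$. In contrast with $d_{k-1}^*$, it never reaches $d$.

\begin{theorem}\label{exponents}
Every polynomial-like map with $d\geq2$ satisfies $d_{k-1}<d$, and all Lyapunov exponents of $\mu$ are at least $\frac12\log(d/d_{k-1})$. If $P_n$ denotes the set of repelling fixed points of $f^n$, then $d^{-n}\sum_{a\in P_n}\delta_a$ converges weakly to $\mu$.
\end{theorem}

Our approach to mixing comes from Wu's work on H\'enon-Sibony maps \cite{Wu}, which builds on \cite{Dinh}. There one has only an upper bound for p.s.h.\ test functions, in terms of their sup norm. Wu adds squares of the observables so that a product and its opposite both become p.s.h., and the added terms then cancel by invariance. Vergamini and Wu \cite{VW} extended this to products of a fixed number of observables, see also \cite{BD} for H\"older observables. We use the same device for general functions of arbitrarily many observables. One correction term serves a whole family of test functions at once, and this is what yields Theorem \ref{bernoulli}.

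The main new difficulty is to obtain the upper bound, because it is false on $V$. Indeed, for $f(z,w)=(z^2,2w)$ and $V=\{|z|<2,|w|<1\}$, the functions $\varphi_j:=\max\{1+j^{-1}\log|w|,0\}$ take values in $[0,1]$ and have integral $0$, while $\sup_V\Lambda^n\varphi_j\to1$ as $j\to\infty$ for each $n$. We prove it on the Zariski closure $X$ of $K$. If it failed there, we could build a p.s.h.\ function on $X$ that decreases linearly under $\Lambda$. The theorems of Skoda and Siu would then put the support of $\mu$ in an analytic set smaller than $X$. Volume estimates were played against Lelong numbers in a similar spirit in \cite{FJ,Gue}, for the equidistribution of currents. The passage from integrability to contraction follows \cite{DS03}, and the construction of periodic points follows Briend and Duval \cite{BrD}.

\section{The Zariski closure of the filled Julia set}

Let $J:=\supp\mu$ and let $X$ be the smallest analytic subset of $V$ containing $J$. The case $X=V$ is allowed. This section collects the elementary properties of $X$. The symbol $\lesssim$ denotes an inequality up to a constant factor. The classical results on analytic sets and p.s.h.\ functions that we use can mostly be found in \cite{Dem}.

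The map $f$ is finite and open. For a $\sigma$-compact set $B\subset U$ we have $\mathbf 1_{f(B)}\leq d\,\Lambda\mathbf 1_B$, so
\begin{equation}\label{image}
\mu(f(B))\leq d\,\mu(B).
\end{equation}
Together with the invariance of $\mu$, this gives $f^{-1}(J)=J$. By (C) and \eqref{image}, the critical points and the critical values of each $f^n$ form sets of $\mu$-measure zero.

\begin{lemma}\label{structure}
\begin{enumerate}
\item The set $X$ has finitely many irreducible components $X_i$, each of positive $\mu$-measure, and $f^{-1}(X)\subset X$.
\item We have $\mu(\Sing X)=0$, and $X$ has pure dimension $s\geq1$.
\item There is $N\geq1$ such that $X\subset f^N(X_i\cap U_N)$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A component of measure zero could be removed from $X$. So each component has positive measure and meets the compact set $J$, and there are finitely many. By minimality, $X_i$ is the smallest analytic set containing $J\cap X_i$.

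Let $Z$ be an irreducible component of $f^{-1}(X_i)$. Since $f$ is finite, open and proper, $\dim Z=\dim X_i$ and $f(Z)=X_i$. By Remmert's theorem $f(Z\cap X)$ is analytic. It contains $f(Z\cap J)=X_i\cap J$, so it equals $X_i$. Hence $\dim(Z\cap X)=\dim Z$, which gives $Z\subset X$.

(2) If $y\in J$ is not critical, the local inverse of $f$ embeds the germ $(X,f(y))$ in the germ $(X,y)$. Therefore the local dimension of $X$ and the dimension of its Zariski tangent space are bounded functions $g$ with $g\circ f\leq g$ almost everywhere. By invariance and ergodicity, both are constant almost everywhere. So $\mu(\Sing X)$ is $0$ or $1$. In the second case $J\subset\Sing X$, which contradicts minimality. Thus almost every point is regular, and all components have the same dimension $s$. Almost every point of $J$ has $d^n$ distinct preimages under $f^n$, so $J$ is infinite and $s\geq1$.

(3) By mixing, there is $N$ such that $\mu(X_i\cap f^{-N}(X_j))>0$ for all $i,j$. Choose a point $y$ of this set that is regular in $X$ and not critical for $f^N$. Near $y$, the set $f^{-N}(X_j)$ has dimension $s$ and lies in the manifold $X$, so it coincides with $X_i$. The analytic set $f^N(X_i\cap U_N)$ thus contains a non-empty open subset of $X_j$, hence all of $X_j$.
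\end{proof}

Suppose for the next lemma that $X\neq V$. By Cartan's Theorem A, there is a holomorphic map $h:V\to\C^q$, vanishing on $X$, whose components generate the ideal sheaf of $X$ near $\overline W$.

\begin{lemma}\label{normal}
There are $c,\kappa>0$ such that for every $n\geq1$,
\begin{enumerate}
\item $\|h\|\leq ce^{-\kappa n}$ on $U_n$;
\item $\|D(h\circ g)(x)\|\leq c$ whenever $x\in X\cap W$ is not a critical value of $f^n$ and $g$ is a local inverse of $f^n$ at $x$.
\end{enumerate}
In particular, $K\subset X$.
\end{lemma}

\begin{proof}
The function
$$u_n(z):=\max_{f^n(y)=z}\log\|h(y)\|$$
is p.s.h.\ on $V$, because it is p.s.h.\ outside the critical values and $e^{u_n}$ is continuous. The numbers $M_n:=\sup_Vu_n=\sup_{U_n}\log\|h\|$ are finite and non-increasing.

Let $x$ be as in (2). All its preimages are simple and lie in $X$, so $u_n(z)\leq\log\|z-x\|+O(1)$ near $x$. With $r:=\dist(W,\partial V)$, the Schwarz lemma for p.s.h.\ functions gives
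\begin{equation}\label{schwarz}
u_n(z)\leq M_n+\log\big(\|z-x\|/r\big)\quad\text{for }\|z-x\|<r.
\end{equation}
This proves (2).

Now fix $x\in J$ that is not a critical value of any iterate. By \eqref{schwarz}, $u_n-M_n\leq-1$ on the ball $B(x,r/e)$. By compactness and the maximum principle, there is $\kappa>0$ such that every non-positive p.s.h.\ function on $V$ that is at most $-1$ on this ball is at most $-\kappa$ on $U$. Hence $M_{n+1}=\sup_Uu_n\leq M_n-\kappa$, and (1) follows.
\end{proof}

\section{Estimates on iterations of p.s.h.\ functions}

We prove two upper bounds. The first one holds on $X$ and requires no regularity.

\begin{proposition}\label{onX}
There are $c>0$ and $0<\theta<1$ such that
$$\Lambda^n\varphi-\lp\mu,\varphi\rp\leq c\,\theta^n\Big(\sup_X\varphi-\lp\mu,\varphi\rp\Big)\quad\text{on }X$$
for all $n\geq0$ and all $\mu$-integrable p.s.h.\ functions $\varphi$ on $V$ that are bounded above.
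\end{proposition}

The proof needs some notation and two lemmas. Let $\rho:\widetilde X\to X$ be a resolution of singularities in the sense of Hironaka. The map $\rho$ is proper, it is biholomorphic over the regular part $X_{\rm reg}$, and $\widetilde X$ is a disjoint union of connected manifolds $\widetilde X_i$ lying over the $X_i$. Let $\Pc$ be the cone of non-positive p.s.h.\ functions on $\widetilde X$ that are not identically $-\infty$ on any component. We also regard them as functions on $X_{\rm reg}$, so they are defined $\mu$-almost everywhere.

Let $\Sigma_n$ be the set of points of $X$ that are singular, or critical values of $f^n$, or images of singular points under $f^n$. It is analytic and $\mu$-null, hence nowhere dense in $X$. At a point of $X\setminus\Sigma_n$, the $d^n$ local inverses of $f^n$ restrict to local biholomorphisms of $X_{\rm reg}$. So for $u\in\Pc$, the function $\Lambda^nu$ is p.s.h.\ and non-positive on $X\setminus\Sigma_n$. It extends uniquely to an element of $\Pc$, and $\lp\mu,\Lambda^nu\rp=\lp\mu,u\rp\in[-\infty,0]$. For functions coming from $V$, this agrees with the earlier definition. We write $T:=\Lambda^N$, with $N$ as in Lemma \ref{structure}.

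Let $\sigma$ be the $2s$-dimensional volume on $X\cap W$, normalized to have mass $1$. Its lift to $\widetilde X$ has compact support and bounded density. Define probability measures $\sigma_n$ on $X\cap U$, for $n\geq1$, by $\lp\sigma_n,\varphi\rp:=\lp\sigma,\Lambda^n\varphi\rp$. Let $\Delta_n$ be the modulus of the determinant of $Df^n$ between the tangent spaces of $X$. Since $Df$ is bounded on the compact set $f^{-1}(\overline W)$, the change of variables formula gives a constant $A>0$ with
\begin{equation}\label{density}
\sigma_n=d^{-n}\Delta_n^2\,\mathbf 1_{f^{-n}(X\cap W)}\,\sigma\leq e^{An}\sigma.
\end{equation}

We also recall a form of the compactness of p.s.h.\ functions. If $E,E'$ are non-empty compact subsets of a connected complex manifold, then all non-positive p.s.h.\ functions on that manifold satisfy
\begin{equation}\label{harnack}
\|u\|_{L^1(E)}\lesssim\big|\max_{E'}u\big|.
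\end{equation}

\begin{lemma}\label{compact}
\begin{enumerate}
\item For each compact set $E\subset\widetilde X$ there is $c_E>0$ such that $\|u\|_{L^1(E)}\leq c_E|\sup Tu|$ for all $u\in\Pc$.
\item The measures $\sigma_n$ converge weakly to $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E_i:=\rho^{-1}(\overline U)\cap\widetilde X_i$. By Lemma \ref{structure}, each point of $X\setminus\Sigma_N$ has a preimage under $f^N$ in $X_i\cap U$. Hence $\sup Tu\leq d^{-N}\max_{E_i}u$ for every $i$, and \eqref{harnack} gives (1).

For (2), it suffices to test against a smooth p.s.h.\ function $\varphi$ on $\C^k$. Put $M_n:=\sup_V\Lambda^n\varphi$. By (B), $M_n\to\lp\mu,\varphi\rp$, so the $\mu$-integral of the non-positive function $\Lambda^n\varphi-M_n$ tends to $0$. As $\mu(X_i)>0$, the maximum of its lift on each $E_i$ tends to $0$. By \eqref{harnack}, $\lp\sigma,\Lambda^n\varphi\rp-M_n\to0$.
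\end{proof}

The following lemma is the central step.

\begin{lemma}\label{integrable}
Every function in $\Pc$ is $\mu$-integrable.
\end{lemma}

\begin{proof}
Assume that $\lp\mu,u\rp=-\infty$ for some $u\in\Pc$.
\smallskip

\textit{Step 1: there is $v\in\Pc$ with $Tv\leq v-1$.} Extended by $0$ on $\Sing X$, the function $u$ is upper semi-continuous on $X$. So $\lp\sigma_n,u\rp\to-\infty$ by Lemma \ref{compact}(2). The numbers $M_n:=\sup T^nu$ are non-increasing. They tend to $-\infty$, because Lemma \ref{compact}(1) gives $|\lp\sigma,T^nu\rp|\lesssim|M_{n+1}|$. Put
$$w_n:=T^nu-M_n\in\Pc\quad\text{and}\quad\delta_n:=M_n-M_{n+1}.$$
Then $Tw_n=w_{n+1}-\delta_n$, so $\sup Tw_n=-\delta_n$ and $\|w_n\|_{L^1(E)}\leq c_E\delta_n$. The functions
$$v_n:=\frac{w_0+\cdots+w_{n-1}}{\delta_0+\cdots+\delta_{n-1}},$$
defined for large $n$, are therefore bounded in $L^1_{\rm loc}(\widetilde X)$. They satisfy
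$$Tv_n=v_n-1+\frac{w_n-w_0}{M_0-M_n}\leq v_n-1-\frac{w_0}{M_0-M_n}.$$
A subsequence converges to some $v\in\Pc$, in $L^1_{\rm loc}$ and outside a set of volume zero. Since $f^N$ sends sets of $2s$-volume zero to sets of $2s$-volume zero, $Tv_n\to Tv$ almost everywhere along this subsequence. Thus $Tv\leq v-1$ almost everywhere, and hence everywhere, both sides being p.s.h.
\smallskip

\textit{Step 2: the Lelong number of $v$ vanishes $\mu$-almost everywhere.} Let $\nu(x)$ be the Lelong number of $v$ at $x$. It is bounded on the compact set $\rho^{-1}(J)$. Lelong numbers are additive and invariant under biholomorphisms, so the Lelong number of $Tv$ at $x\in X\setminus\Sigma_N$ is $\Lambda^N\nu(x)$. By Step 1, $\Lambda^N\nu\geq\nu$ holds $\mu$-almost everywhere. The two sides have the same integral, so they are equal almost everywhere. For bounded $\psi$, mixing gives
$$\lp\mu,\nu\psi\rp=\big\lp\mu,(\Lambda^{nN}\nu)\psi\big\rp=\big\lp\mu,\nu\,(\psi\circ f^{nN})\big\rp\longrightarrow\lp\mu,\nu\rp\lp\mu,\psi\rp.$$
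Hence $\nu$ equals a constant $\nu_0$ almost everywhere.

Suppose that $\nu_0>0$. By Siu's theorem, $\{\nu\geq\nu_0\}$ is an analytic subset of $\widetilde X$ of dimension less than $s$. Its image under $\rho$ is analytic and has full $\mu$-measure, so it contains $J$. This contradicts the definition of $X$. Thus $\nu_0=0$.
\smallskip

\textit{Step 3: $\lp\sigma_n,|v|\rp=o(n)$.} Skoda's theorem states that $e^{-\alpha v}$ is integrable near any point where $\alpha\nu<2$. In particular, $e^{-\alpha_0v}\in L^1(\sigma)$ for some $\alpha_0>0$.

Fix $\ep>0$. By Step 2, the closed subset $\rho(\{\nu\geq\ep\})$ of $V$ is $\mu$-null. Choose an open neighborhood $O$ of it with $\mu(\overline O)<\ep$. Then $\sigma_n(O)<\ep$ for large $n$, and $e^{-v/\ep}$ is $\sigma$-integrable outside $O$ by Skoda's theorem. From $t\leq e^t$ we get $\alpha|v|\leq An+e^{-An}e^{-\alpha v}$. So \eqref{density} gives, for every Borel set $B$ and every $\alpha>0$,
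$$\int_B|v|\,d\sigma_n\leq\frac{An}{\alpha}\,\sigma_n(B)+\frac1\alpha\int_Be^{-\alpha v}\,d\sigma.$$
Apply this to $O$ with $\alpha=\alpha_0$, and to its complement with $\alpha=1/\ep$. We obtain
$$\limsup_{n\to\infty}\frac1n\lp\sigma_n,|v|\rp\leq A\ep\,(1+1/\alpha_0).$$
As $\ep$ is arbitrary, Step 3 is proved.
\smallskip

On the other hand, Step 1 gives $T^nv\leq-n$, so $\lp\sigma_{nN},|v|\rp\geq n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onX}]
We claim that there is $0<\tau<1$ with
$$\sup Tu\leq\tau\lp\mu,u\rp\quad\text{for all }u\in\Pc.$$
Otherwise, by Lemma \ref{integrable} and homogeneity, there are $u_j\in\Pc$ with $\lp\mu,u_j\rp=-1$ and $|\sup Tu_j|\leq2^{-j}$. By Lemma \ref{compact}(1), the sum $\sum u_j$ belongs to $\Pc$. It is not $\mu$-integrable, which contradicts Lemma \ref{integrable}.

Now assume $\lp\mu,\varphi\rp=0$ and put $M:=\sup_X\varphi$. Since $\varphi$ is integrable and $\mu(X_i)>0$ for all $i$, the function $\varphi\circ\rho-M$ belongs to $\Pc$. The claim gives $\sup_XT\varphi\leq(1-\tau)M$. We iterate this and use that $\Lambda$ does not increase the supremum on $X$. The result follows with $\theta:=(1-\tau)^{1/N}$ and $c:=(1-\tau)^{-1}$.
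\end{proof}

The second upper bound holds on all of $V$ but requires some regularity. It is needed only for Theorem \ref{exponents}.

\begin{proposition}\label{onV}
There are $c>0$ and $0<\gamma<1$ such that $\Lambda^n\varphi-\lp\mu,\varphi\rp\leq c\,\gamma^n$ on $V$, for all $n\geq0$ and all $1$-Lipschitz p.s.h.\ functions $\varphi$ on $V$.
\end{proposition}

If $X=V$, this follows from Proposition \ref{onX}. For the rest of the section assume $X\neq V$, and let $h$ be as in Lemma \ref{normal}.

\begin{lemma}\label{goodpoints}
There is $A_1>0$ such that $\sigma_n\big\{\|(Df^n)^{-1}\|>e^{A_1n}\big\}\lesssim e^{-n}$ for $n\geq1$.
\end{lemma}

\begin{proof}
Consider $y$ such that $x:=f^n(y)\in(X\cap W)\setminus\Sigma_n$. We have $|\Jac f^n(y)|=\Delta_n(y)\Delta_n^\perp(y)$, where $\Delta_n^\perp$ is the modulus of the determinant of the induced map $\C^k/T_yX\to\C^k/T_xX$. By \eqref{density}, $\sigma_n\{\Delta_n<e^{-n}\}\leq e^{-2n}$.

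Put $\eta:=\|\bigwedge^{k-s}Dh\|$. As $h$ generates the ideal of $X$, the kernel of $Dh(y)$ is $T_yX$. So if $g$ is the local inverse of $f^n$ with $g(x)=y$, then
$$\big\|{\textstyle\bigwedge^{k-s}}D(h\circ g)(x)\big\|=\eta(y)/\Delta_n^\perp(y).$$
Lemma \ref{normal}(2) gives $\eta(y)\lesssim\Delta_n^\perp(y)$. The function $\log\eta$ is p.s.h.\ and not identically $-\infty$ on any $X_i$. Hence $\eta^{-\beta}\in L^1(\sigma)$ for some $\beta>0$, and \eqref{density} yields
$$\sigma_n\big\{\eta<e^{-(A+1)n/\beta}\big\}\lesssim e^{-n}.$$

Outside these two exceptional sets, $|\Jac f^n|^{-1}$ is at most exponential in $n$. So is $\|Df^n\|$ on $f^{-n}(W)$. We conclude with the inequality $\|(Df^n)^{-1}\|\leq\|Df^n\|^{k-1}|\Jac f^n|^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onV}]
We may assume that $\lp\mu,\varphi\rp=0$, so that $|\varphi|\lesssim1$. We may also assume that $n$ is large and that $\theta\geq e^{-1}$.

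Call $y\in f^{-n}(W)$ \textit{good} if $\|Df^n(y)^{-1}\|\leq e^{A_1n}$. On an exponentially small ball around $y$, the map $f^n$ is defined and its $\Cc^2$ norm is at most exponential in $n$. The inverse function theorem then gives constants $A_2,A_3\geq1$ such that, for every good $y$, the map $f^n$ is injective on $B(y,2e^{-A_2n})$ and
$$f^n\big(B(y,e^{-A_2n})\big)\supset B\big(f^n(y),e^{-A_3n}\big).$$

Let $x\in(X\cap W)\setminus\Sigma_n$, and let $b(x)$ be the proportion of its preimages under $f^n$ that are not good. The balls of radius $e^{-A_2n}$ around its good preimages are pairwise disjoint. If $t\in\C^k$ and $\|t\|<e^{-A_3n}$, each of these balls contains a preimage of $x+t$. Therefore
$$|\Lambda^n\varphi(x+t)-\Lambda^n\varphi(x)|\lesssim e^{-n}+b(x).$$
Put $u_t(x):=\max\{\Lambda^n\varphi(x+t),0\}$. Proposition \ref{onX} and Lemma \ref{goodpoints} give $\lp\sigma,u_t\rp\lesssim\theta^n$.

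The function $u_t$ is continuous, non-negative and p.s.h.\ on $W$. So the current $u_t[X]$ and its $\ddc$ are positive, and $r^{-2s}\int_{B(x,r)}u_t\,d\sigma$ increases with $r$ (see \cite{Sko}). Letting $r\to0$, we get the mean value inequality $u_t(x)\lesssim r^{-2s}\lp\sigma,u_t\rp$ whenever $x\in X$ and $B(x,r)\subset W$. Hence
\begin{equation}\label{tube}
\Lambda^n\varphi(z)\lesssim\theta^n\quad\text{for all }z\in U\text{ with }\dist(z,X)<e^{-A_3n}.
\end{equation}

By \L ojasiewicz's inequality, $\dist(\cdot,X)\lesssim\|h\|^a$ on $U$ for some $a>0$. By Lemma \ref{normal}(1), there is then an integer $p$, independent of $n$, such that \eqref{tube} applies to every $z\in U_{pn}$. Thus $\Lambda^{(p+1)n}\varphi\lesssim\theta^n$ on $V$. Since $\sup_V\Lambda^n\varphi$ is non-increasing, we can take $\gamma:=\theta^{1/(p+1)}$.
\end{proof}

\section{Proofs of the main theorems}

We first turn the upper bound of Proposition \ref{onX} into a two-sided estimate for functions of many observables. Let $I$ be a finite set, and let $a_i,b_i\geq1$, $i\in I$, be numbers with $\sum1/b_i\leq1$. We call a $\Cc^2$ function $H$ on $[0,1]^I$ \textit{admissible} if
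$$|H|\leq1,\quad|\partial_iH|\leq a_i\quad\text{and}\quad|\partial_i\partial_{i'}H|\leq a_ia_{i'}\quad\text{for all }i,i'\in I.$$
The next lemma is a weighted version of \cite[Lemma 3.1]{Wu} and of its extension in \cite{VW}.

\begin{lemma}\label{squares}
If $H$ is admissible and the $u_i$ are p.s.h.\ functions with values in $[0,1]$, then the two functions
$$\pm H\big((u_i)_{i\in I}\big)+\sum_{i\in I}a_i^2b_i\,(u_i^2+u_i)$$
are p.s.h.
\end{lemma}

\begin{proof}
Put $G(t):=\pm H(t)+\sum a_i^2b_i(t_i^2+t_i)$. On $[0,1]^I$ we have $\partial_iG\geq a_i^2b_i-a_i\geq0$. For $\xi\in\R^I$, the Cauchy-Schwarz inequality gives
$$\Big|\sum_{i,i'}\partial_i\partial_{i'}H\,\xi_i\xi_{i'}\Big|\leq\Big(\sum_ia_i|\xi_i|\Big)^2\leq\sum_ia_i^2b_i\xi_i^2.$$
So $G$ is convex and non-decreasing in each variable. Its composition with p.s.h.\ functions is therefore p.s.h.
\end{proof}

\begin{lemma}\label{family}
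Let $\theta$ be as in Proposition \ref{onX} and let $D$ be an open neighborhood of $K$. For $i\in I$, let $\varphi_i:D\to[0,1]$ be p.s.h.\ and let $j_i\in\{0,\dots,m\}$. Put $\Psi_H:=H\big((\varphi_i\circ f^{j_i})_{i\in I}\big)$. Then every finite family $\Hc$ of admissible functions satisfies
$$\int\max_{H\in\Hc}\big|\Lambda^{m+n}\Psi_H-\lp\mu,\Psi_H\rp\big|\,d\mu\leq c\,\theta^nS,\quad\text{where}\quad S:=1+\sum_{i\in I}a_i^2b_i\,\theta^{m-j_i},$$
for all $n\geq0$. The constant $c$ depends only on $f$ and $D$.
\end{lemma}

\begin{proof}
Choose $n_0$ with $U_{n_0}\subset D$. The left-hand side is at most $2$, so we may assume that $n\geq n_0$. Define
$$q_i:=\varphi_i^2+\varphi_i-\lp\mu,\varphi_i^2+\varphi_i\rp\quad\text{and}\quad Q:=\sum_{i\in I}a_i^2b_i\,q_i\circ f^{j_i}.$$
The function $\Lambda^{n_0}q_i$ is p.s.h.\ on $V$, is at most $2$, and has integral $0$. By Proposition \ref{onX},
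$$\Lambda^{m+n_0}(q_i\circ f^{j_i})=\Lambda^{m-j_i}(\Lambda^{n_0}q_i)\lesssim\theta^{m-j_i}\quad\text{on }X.$$
By Lemma \ref{squares}, the bounded functions
$$\Lambda^{m+n_0}\Big(\pm\big(\Psi_H-\lp\mu,\Psi_H\rp\big)+Q\Big)$$
are p.s.h.\ on $V$. They have integral $0$, and the previous estimate bounds them above on $X$ by a constant times $S$. Applying Proposition \ref{onX} to them, we find
$$\pm\big(\Lambda^{m+n}\Psi_H-\lp\mu,\Psi_H\rp\big)\leq c\,\theta^nS-\Lambda^{m+n}Q\quad\text{on }X.$$
The right-hand side depends neither on the sign nor on $H$. We take the maximum and integrate. The last term disappears because $\lp\mu,Q\rp=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
By homogeneity, assume that $\|\varphi_j\|_{L^\infty(D)}=1$ for all $j$. Apply Lemma \ref{family} with $I:=\{0,\dots,m\}$, the observable $(\varphi_j+1)/2$ at time $j$, and
$$H(t):=\prod_{j=0}^m(2t_j-1),\quad a_j:=2,\quad b_j:=2(m-j+1)^2.$$
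Then $\Psi_H=\Phi$, and $S$ is bounded independently of $m$. Hence $\|\Lambda^{m+n}\Phi-\lp\mu,\Phi\rp\|_{L^1(\mu)}\lesssim\theta^n$. It remains to pair with $\psi$ and use (A).
\end{proof}

\begin{proof}[Proof of Theorem \ref{bernoulli}]
After a translation and a dilation, $V$ lies in the cube $[0,1]^{2k}$. The real coordinates $x_1,\dots,x_{2k}$ are then p.s.h.\ functions on $V$ with values in $[0,1]$. Monotone functions are differentiable almost everywhere, so for Lebesgue almost every $t$ we have $\mu\{|x_i-t|\leq\ep\}=O(\ep)$. Let $\Ac$ be a partition of $\C^k$ cut out by finitely many hyperplanes $\{x_i=t\}$ with this property. We show that $\Ac$ is weak Bernoulli.

For $E\in\Ac$ and $0<\ep\leq1$, let $\chi_E^\ep$ be the convolution of $\mathbf 1_E$ with a standard mollifier at scale $\ep$. These functions form a partition of unity, and they agree with the $\mathbf 1_E$ outside a set of $\mu$-measure $O(\ep)$. For some $C\geq1$, all first and second partial derivatives satisfy
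$$\sum_E|\partial\chi_E^\ep|\leq C\ep^{-1}\quad\text{and}\quad\sum_E|\partial\partial'\chi_E^\ep|\leq C^2\ep^{-2}.$$

Fix $m,n\geq0$ and put $\delta:=\theta^{1/3}$ and $\ep_j:=\delta^{n+m-j}$. For a word $w=(E_0,\dots,E_m)$ in $\Ac^{m+1}$, define
$$E_w:=\bigcap_{j=0}^mf^{-j}(E_j)\quad\text{and}\quad\chi_w:=\prod_{j=0}^m\chi_{E_j}^{\ep_j}\circ f^j.$$
The sum $\sum_w|\chi_w-\mathbf 1_{E_w}|$ is at most $2$. By invariance, it vanishes outside a set of measure $O(\sum\ep_j)$. So
\begin{equation}\label{smoothing}
\sum_w\|\chi_w-\mathbf 1_{E_w}\|_{L^1(\mu)}\lesssim\delta^n.
\end{equation}

We apply Lemma \ref{family} to the $2k$ real coordinates at each of the times $j=0,\dots,m$. For the coordinates at time $j$ we use the constants $a=C/\ep_j$ and $b=4k(m-j+1)^2$. The family $\Hc$ consists of the functions
$$H(z_0,\dots,z_m):=\sum_w\pm\prod_{j=0}^m\chi_{E_j}^{\ep_j}(z_j),$$
with all possible choices of signs. They are admissible, and
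$$S\lesssim\delta^{-2n}\sum_{l\geq0}(l+1)^2\delta^{-2l}\theta^l\lesssim\delta^{-2n}.$$
The maximum over the signs is a sum of absolute values. So the lemma gives
$$\sum_w\big\|\Lambda^{m+n}\chi_w-\lp\mu,\chi_w\rp\big\|_{L^1(\mu)}\lesssim\delta^n.$$
By \eqref{smoothing}, the same holds with $\mathbf 1_{E_w}$ in place of $\chi_w$. Hence every finite Borel partition $\mathscr B$ satisfies
$$\sum_w\sum_{B\in\mathscr B}\big|\mu\big(E_w\cap f^{-m-n}(B)\big)-\mu(E_w)\mu(B)\big|\lesssim\delta^n,$$
uniformly in $m$ and $\mathscr B$. Thus $\Ac$ is weak Bernoulli.

By the theorem of Friedman and Ornstein \cite{FO}, the factor of the natural extension generated by $\Ac$ is Bernoulli. Take an increasing sequence of such partitions whose diameters on $K$ tend to $0$. The corresponding factors increase to the whole natural extension. By Ornstein's theorems \cite{Orn}, an increasing limit of Bernoulli factors is Bernoulli, and Bernoulli shifts of equal entropy are isomorphic. The entropy is $\log d$ by (A).
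\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Recall that (1) is equivalent to the $\mu$-integrability of all p.s.h.\ functions on $V$. By Josefson's theorem, a pluripolar set lies in the polar set of a p.s.h.\ function on $\C^k$. So (1) implies (2), and (2) clearly implies (3).

Assume (3). Then $X=V$ by Lemma \ref{normal}. If $\varphi\not\equiv-\infty$ is p.s.h.\ on $V$, then $\Lambda\varphi-\sup_U\varphi$ belongs to $\Pc$. By Lemma \ref{integrable}, $\lp\mu,\varphi\rp=\lp\mu,\Lambda\varphi\rp$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponents}]
\textit{The dynamical degree.} Put $\varphi(z):=\|z\|^2$ and $u_n:=\Lambda^n\varphi-\sup_V\Lambda^n\varphi$. By Proposition \ref{onV},
$$\big|\max_Ku_n\big|\leq|\lp\mu,u_n\rp|\lesssim\gamma^n.$$
By \eqref{harnack}, $u_n=O(\gamma^n)$ in $L^1_{\rm loc}(V)$. So the mass $e_n$ of $\ddc u_n=d^{-n}(f^n)_*\omega$ on $W$ is $O(\gamma^n)$. Hence $d_{k-1}\leq\gamma d<d$.
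\smallskip

\textit{The exponents.} Put $L:=\lp\mu,\log|\Jac f|\rp$. By (B) and (C), we have uniformly on $W$
$$\Lambda^n\log|\Jac f^n|=\sum_{j=1}^n\Lambda^j\log|\Jac f|\leq nL+o(n).$$
The adjugate matrix $\adj Df^n=(\Jac f^n)(Df^n)^{-1}$ is holomorphic, so $w_n:=\Lambda^n\log\|\adj Df^n\|$ is p.s.h.\ on $V$. The inequality between the geometric and arithmetic means gives
$$e^{2w_n}\leq e^{2nL+o(n)}\,\Lambda^n\big(\|(Df^n)^{-1}\|^2\big)$$
on $W$, outside the critical values. The Lebesgue integral of the last factor over $W$ is $O(e_n)$. By the mean value inequality, $\max_Kw_n\leq nL+\frac12\log e_n+o(n)$. Therefore
$$\frac1n\int\log\|(Df^n)^{-1}\|\,d\mu=\frac1n\lp\mu,w_n\rp-L\leq\frac{\log e_n}{2n}+o(1).$$
The left-hand side converges to the opposite of the smallest Lyapunov exponent. So this exponent is at least $\frac12\log(d/d_{k-1})$.
\smallskip

\textit{The periodic points.} We can now follow \cite{BrD}. Let $\widehat\mu$ be the natural extension of $\mu$ to the space of sequences $\widehat x=(x_n)_{n\geq0}$ in $K$ with $f(x_{n+1})=x_n$. Choose $p\geq1$ and $\lambda>0$ with $\int\log\|(Df^p)^{-1}\|\,d\mu=-2\lambda$, and put $\beta_j:=\|Df^p(x_{jp})^{-1}\|$. By Birkhoff's theorem, almost every $\widehat x$ satisfies
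$$\log(\beta_1\cdots\beta_j)=-2\lambda j+o(j),\quad\text{and hence}\quad\log\beta_j=o(j).$$
By the inverse function theorem, the inverse branch of $f^p$ sending $x_{(j-1)p}$ to $x_{jp}$ is defined and $e^\lambda\beta_j$-Lipschitz on a ball of radius $c(1+\beta_j)^{-2}$, for a fixed $c>0$. These radii decay at most subexponentially, while the products of the Lipschitz constants decay exponentially. So all these branches can be composed on some ball around $x_0$. The remaining times are reached by composing with $f,\dots,f^{p-1}$.

Let $E_r$ be the set of $\widehat x$ such that every $f^n$ has an inverse branch on $B(x_0,r)$ that sends $x_0$ to $x_n$ and has Lipschitz constant at most $r^{-1}e^{-\lambda n/(2p)}$. We have shown that $\widehat\mu(E_r)\to1$ as $r\to0$. The images $\mu_r$ of $\widehat\mu|_{E_r}$ under $\widehat x\mapsto x_0$ thus increase to $\mu$.

Let $B'\Subset B$ be concentric balls of radius less than $r/2$, with $\mu(B)>0$. For large $n$, each $\widehat x\in E_r$ with $x_0\in B$ and $x_n\in B'$ gives a contracting inverse branch $g$ of $f^n$ with $g(B)\Subset B$. Its fixed point belongs to $P_n$. Distinct branches have disjoint images, and $\mu(g(B))=d^{-n}\mu(B)$ by (A). Since $\widehat\mu$ is mixing,
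$$d^{-n}\mu(B)\,\#(P_n\cap B)\geq\widehat\mu\{\widehat x\in E_r:\,x_0\in B,\ x_n\in B'\}\longrightarrow\mu_r(B)\mu(B').$$
Let $\mu'$ be a limit value of $d^{-n}\sum_{a\in P_n}\delta_a$. Letting $B'$ increase to $B$, we get $\mu'(\overline B)\geq\mu_r(B)$ for all small balls $B$. Besicovitch's covering theorem gives $\mu'\geq\mu_r$, and hence $\mu'\geq\mu$.

Finally, assume that $0\in V$. For $0\leq t\leq1$, the solutions of $f^n(z)=tz$ stay in a compact subset of $U_n$, by convexity of $V$. They are therefore isolated, and their number with multiplicity does not depend on $t$. It equals $d^n$ for $t=0$. So $\#P_n\leq d^n$, the mass of $\mu'$ is at most $1$, and $\mu'=\mu$.
\end{proof}

\begin{remark}\rm
With two observables, boundedness is not needed. Let $\varphi$ be any $\mu$-integrable p.s.h.\ function near $K$. Proposition \ref{onX}, applied to $\Lambda^{n_0}\varphi$ for a large $n_0$, bounds $\Lambda^n\varphi-\lp\mu,\varphi\rp$ above by $O(\theta^n)$ on $X$. This function has integral $0$, so its norm in $L^1(\mu)$ is also $O(\theta^n)$.
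\end{remark}

\begin{remark}\rm
The rate $\theta$ comes from a compactness argument and is not explicit. We have not treated the description in \cite{DS03} of the points whose preimages fail to equidistribute. We also do not know whether exponential mixing holds for all the horizontal-like maps of \cite{DNS}. Lemma \ref{integrable} relies on theorems about p.s.h.\ functions, whereas currents of higher bidegree appear in that setting.
\end{remark}

\end{document}
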